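\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dive}{div}

\title{Vanishing Viscosity Solutions of Radial Nonlinear Elastodynamics\\
with Large Data and Positive Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
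We prove that the equations of three-dimensional nonlinear elastodynamics have
global radially symmetric weak solutions for arbitrarily large radial data of
finite energy without an initial cavity, both in a ball and in the whole space.
The material is of Hadamard type with a softening volumetric term. This class
contains the Ciarlet--Geymonat energies and standard compressible neo-Hookean
and Mooney--Rivlin energies, which are polyconvex and blow up as the Jacobian
tends to zero. At every time the deformation is injective, has positive
Jacobian, and satisfies the energy inequality. The Piola stress is locally
integrable, the equation holds across the centre, and mechanical energy is
dissipated locally wherever the state stays bounded and away from total
compression. The solutions are strong limits of a viscous approximation on
annuli, designed so that a maximum principle keeps the Jacobian positive. The
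convergence proof rests on a compensated compactness argument that needs only
an $L^1$ bound on the stress.
\end{abstract}

\section{Introduction}

The motion $\by(t,X)$ of a homogeneous hyperelastic body $\Omega\subset\R^3$
with stored energy $W$ is governed by
\begin{equation}\label{3d}
\by_{tt}=\dive DW(\nabla\by),\qquad \det\nabla\by>0 .
\end{equation}
We take $\Omega=\{|X|<\ell\}$ with $\ell=1$ or $\ell=\infty$, and study radial
motions $\by=y(t,r)X/r$, $r=|X|$, of an isotropic material. Put
$\Phi(v,b)=W(\diag(v,b,b))$. Then \eqref{3d} becomes
\begin{equation}\label{radial}
y_{tt}=\frac1{r^2}\big(r^2\Phi_v(v,b)\big)_r-\frac1r\Phi_b(v,b),
\qquad v=y_r>0,\quad b=\frac yr>0 .
\end{equation}
The stored energy is assumed to be of Hadamard type:
\begin{equation}\label{W}
W(F)=\frac{\mu_1}2|F|^2+\frac{\mu_2}2|\cof F|^2+h(\det F),
\qquad \mu_1>0,\quad\mu_2\ge0,
\end{equation}
where $h\in C^\infty(0,\infty)$ and, for some $K_0>0$,
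\begin{align}
&0<-Jh'''(J)\le K_0h''(J) &&\text{for all }J>0,\label{H1}\\
&-Jh'''(J)\ge K_0^{-1}h''(J),\qquad J^2h''(J)\ge K_0^{-1}
&&\text{for }0<J\le1.\label{H2}
\end{align}
Thus $h$ is convex, the response is softening, and $h$ blows up at $J=0$ at
least logarithmically. Examples are $h=\mu_3J^2-\mu_4\log J$ as in
Ciarlet--Geymonat \cite{CG}, $h=\mu_3J^2+\mu_4J^{-s}$, and $h=(J-1)\log J$,
where $\mu_3\ge0$ and $\mu_4,s>0$. Any affine function may be added to $h$.
For a given stretch $\lambda>0$, we prescribe
\begin{equation}\label{data}
(y,y_t)|_{t=0}=(y_0,u_0),\qquad \lim_{r\to\ell}\frac{y(t,r)}r=\lambda .
\end{equation}

Global existence in nonlinear elastodynamics is one of the problems discussed
in Ball's survey \cite{Ball02}. Small smooth solutions are global under a null
condition \cite{Agemi,Sideris}, whereas genuinely nonlinear radial waves form
singularities \cite{John}. In one space dimension, large weak solutions were
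obtained by compensated compactness by DiPerna \cite{DiPerna} in $L^\infty$,
and by Lin \cite{Lin} and Shearer \cite{Shearer} in $L^p$. In these $L^p$
theories the stress is a regular function, defined on the whole line, of the
strain alone. In three dimensions, Demoulini--Stuart--Tzavaras \cite{DST}
constructed measure-valued solutions for polyconvex energies, without the
constraint on the Jacobian.

The static theory of \eqref{radial} goes back to Ball \cite{Ball82}.
Pericak-Spector and Spector \cite{PS} found self-similar cavitating motions for
\eqref{W} with $\mu_2=0$, $h''>0$, and $h'''<0$; see also \cite{GT}. For
general data, the closest work is that of Miroshnikov--Tzavaras \cite{MT}. They
considered \eqref{radial} and \eqref{data} in the ball, for a class of
polyconvex energies, and constructed a time-discrete scheme that keeps the
Jacobian positive and decreases the energy. Their conclusion about the limit is
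conditional on the pointwise convergence of the scheme. To our knowledge, the
existence of global weak solutions of \eqref{radial} for general large data has
remained open for elastic solids whose energy blows up at zero Jacobian. We
prove it here for all materials \eqref{W}--\eqref{H2}.

The strategy is taken from Chen--Schrecker \cite{CS}, who treated transonic
nozzle flows and spherically symmetric gas flows, building on
Chen--Perepelitsa \cite{CP1,CP2}. The singular end of the domain is cut off.
The artificial viscosity and boundary conditions are then chosen so that a
maximum principle for Riemann invariants solves the approximate problem.
Neither these pointwise bounds nor the inner boundary condition have to survive
the limit, because compactness comes from the energy and from local integral
estimates.

Three new difficulties arise for solids. First, the stress is bounded only in
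$L^1$ and the entropies are not explicit, so the framework of \cite{CP1} does
not apply. We prove a replacement for it. Second, the stress may concentrate
under compression. We therefore pass to the limit in the balance laws of
bounded entropies, whose fluxes are of lower order than the stress, and recover
the momentum equation afterwards. Third, the wave speed depends on $y$, which
produces source terms as large as the energy. We show that these can
concentrate only along two strips of the state space, and we exclude this by an
entropy whose source has a sign.

The paper is arranged as follows. In \S2 we introduce the entropies and the
notion of solution, and state the main result, Theorem \ref{main}. The
approximate solutions are constructed in \S3, and the uniform estimates are
derived in \S4. Strong convergence is proved in \S5. In \S6 we identify the
limit.

\section{Admissible Solutions and Main Theorem}

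\subsection{Normalization}
Replacing $y$ by $y/\lambda$ and $W$ by $\lambda^{-2}W(\lambda\,\cdot)$, we may
assume $\lambda=1$. For radial maps, with $F=\nabla\by$ and $J=\det F=vb^2$,
\[
r^2\tr F=(r^2y)_r,\qquad r^2\tr\cof F=(ry^2)_r,\qquad r^2J=\tfrac13(y^3)_r .
\]
These are null Lagrangians. In particular, for increasing $y\ge0$ that is
locally absolutely continuous, $\cof F$ is locally integrable and divergence
free in $\Omega$. Subtracting an affine function from $h$ therefore does not
change the equation, and we assume
\[
\lambda=1,\qquad h(1)=h'(1)=0 .
\]
Then $h\ge0$ and $h(\infty)=\infty$. Since $h''$ decreases, $h'\le h''(1)J$ and
$h\le h''(1)J^2$ for $J\ge1$.

\begin{lemma}\label{hlemma}
There is $M>0$ such that
\begin{align*}
&J^2h''+J|h'|\le M(1+h),\qquad |h'|^2\le Mh(1+h'')&&\text{for }J>0,\\
&\sqrt{h''}+Jh''+h\le M(1+|h'|)&&\text{for }J\le1 .
\end{align*}
As $J\to0$, we have $h\to\infty$, $\int_J^1\sqrt{h''}\to\infty$, and
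$h=o(|h'|)$.
\end{lemma}

\begin{proof}
For $J\le1$ we have $|h'|=\int_J^1h''$ and $h=\int_J^1(s-J)h''(s)\,ds$. Hence
$h\le|h'|$ and, splitting the integral at $2J$, $J|h'|\le J^2h''+h$. By
\eqref{H1}, $h''\ge3^{-K_0}h''(J)$ on $[J,3J]$. So $Jh''\le M|h'|$ and
$J^2h''\le Mh$ for $J\le\frac13$. By \eqref{H2}, $\sqrt{h''}\le MJh''$ for
$J\le1$, and the first two limits hold. The third follows from
$h(J)\le h(\delta)+\delta|h'(J)|$ for $J<\delta<1$. For $J\ge1$, the concavity
of $h'$ gives $(J-1)h''\le h'$ and $(J-1)h'\le2h$. Finally,
$|h'|^2=2\int_1^Jh'h''\le2h\max\{h''(J),h''(1)\}$.
\end{proof}

We use the unknowns $J$, $u=y_t$, and $b$. Define
\[
\beta(b)=\mu_1b^{-4}+2\mu_2b^{-2},\qquad c(J,b)=\big(h''(J)+\beta(b)\big)^{1/2}.
\]
Then $\Phi=h(J)+\frac12\beta J^2+\mu_1b^2+\frac12\mu_2b^4$, and
\[
\Phi_v=b^2(h'+\beta J),\qquad
\Phi_b=\frac{2J}b(h'+\beta J)+\frac{\beta'}2(J^2-b^6).
\]
Here $\Phi_b$ is taken at fixed $v$. All other $b$-derivatives below are taken
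at fixed $(J,u)$. Since $rb^2b_r=J-b^3$, equation \eqref{radial} takes the form
\begin{equation}\label{system}
J_t=b^2u_r+\frac{2Ju}{rb},\qquad
u_t=\mathcal N:=b^2c^2J_r+\frac{\beta'}{2r}(J-b^3)^2,\qquad b_t=\frac ur .
\end{equation}

\subsection{Entropy}
We call $(\eta,q)(J,u,b)$ an entropy pair if
\begin{equation}\label{pair}
\eta_J+q_u=0,\qquad q_J+c^2\eta_u=0 .
\end{equation}
By the chain rule, smooth solutions of \eqref{system} then satisfy
\begin{equation}\label{balance}
(r^2\eta)_t+(y^2q)_r=rG,
\end{equation}
where
\begin{equation}\label{G}
G=u\eta_b+(J-b^3)q_b+\frac{2J}b(u\eta_J+q)+\frac{\beta'}2(J-b^3)^2\eta_u .
\end{equation}
The momentum pair $(u,-h'-\beta J)$ has $G=-\Phi_b$, and its balance law is
\eqref{radial}. The energy pair
$(\eta^*,q^*)=(\frac12u^2+\Phi,\,-u(h'+\beta J))$ has $G=0$. We call the pairs
\[
\big(\alpha_0(b)+\alpha_1(b)J,\ \alpha_2(b)-\alpha_1(b)u\big)
\]
\emph{trivial}. They have $\eta_u=0$, so \eqref{balance} holds for every smooth
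$y>0$ with $u=y_t$. Its terms are at most quadratic in $(J,u)$, so by
mollification it also holds for every continuous $y>0$ in $H^1_{\rm loc}$.

For $N\ge1$ and smooth $\psi,\chi$, the pair \emph{generated by $(\psi,\chi)$
at $J=N$} is the solution of the linear hyperbolic system \eqref{pair} with
$(\eta,q)(N,u,b)=(\psi(u),\chi(u))$. It is smooth in
$(0,\infty)\times\R\times(0,\infty)$. Its value at $(J,u,b)$ depends only on
the data between the Riemann invariants
\begin{equation}\label{wz}
w=u+\int_J^Nc(s,b)\,ds,\qquad z=u-\int_J^Nc(s,b)\,ds .
\end{equation}
If $\psi,\chi\in C_c^\infty(\R)$, we say that the pair is \emph{compactly
generated}.

\subsection{Admissible Solutions}
The energy relative to the homogeneous state is
\[
E[y,u]=\int_0^\ell\Big(\frac12u^2+\frac{\mu_1}2|F-I|^2
+\frac{\mu_2}2|\cof F-I|^2+h(J)\Big)r^2\,dr,\qquad F=\diag(v,b,b).
\]
Its integrand differs from $\eta^*$ by null Lagrangians.

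\begin{definition}\label{def}
A continuous function $y$ on $[0,\infty)\times(0,\ell)$, of class
$H^1_{\rm loc}$, is an \emph{admissible finite-energy solution} of
\eqref{radial} and \eqref{data} if the following hold.
\begin{enumerate}
\item[(i)] The velocity $u=y_t$ is weakly continuous in time in $L^2(r^2dr)$,
and \eqref{data} holds. For every $t\ge0$, we have
$y(t)\in H^1_{\rm loc}(0,\ell)$, $y(t)>0$, $y_r(t)>0$ a.e., and
\[
E[y(t),u(t)]\le E[y_0,u_0].
\]
\item[(ii)] $DW(\nabla\by)$ is integrable on bounded subsets of
$(0,\infty)\times\Omega$. For all
$\varphi\in C_c^\infty([0,\infty)\times\Omega;\R^3)$,
\[
\int_0^\infty\!\!\int_\Omega\big(\by_t\cdot\varphi_t-DW(\nabla\by):\nabla\varphi\big)\,dX\,dt
+\int_\Omega u_0\frac X{|X|}\cdot\varphi(0,X)\,dX=0 .
\]
\item[(iii)] In every open subset of $(0,\infty)\times(0,\ell)$ on which
$|u|+J+J^{-1}$ is essentially bounded,
\[
\big(r^2(\tfrac12u^2+\Phi)\big)_t-(r^2u\Phi_v)_r\le0\qquad\text{in }\mathcal D' .
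\]
\end{enumerate}
\end{definition}

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $W$ satisfy \eqref{W}--\eqref{H2}, and let $\ell\in\{1,\infty\}$. Let $y_0$
be locally absolutely continuous, with $y_0(0+)=0$, $y_0'>0$ a.e., and
$y_0(1)=1$ if $\ell=1$. Suppose that $E_0:=E[y_0,u_0]<\infty$. Then problem
\eqref{radial} and \eqref{data} has a global admissible finite-energy solution.

Along a subsequence, the approximate solutions of \S3 converge to it:
$y^j\to y$ locally uniformly, and $(J^j,u^j)\to(J,u)$ a.e.\ and in
$L^p_{\rm loc}([0,\infty)\times(0,\ell))$ for $p<2$.

If $\mu_2>0$, or if $h(J)/J\to\infty$ as $J\to\infty$, then no cavity forms,
and $\by(t,\cdot)$ is a homeomorphism of $\overline\Omega$ for every $t\ge0$.
\end{theorem}

\begin{remark}
The data need not be small, bounded, or of bounded variation, and the initial
Jacobian need not be bounded away from zero. The test functions in (ii) need
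not be radial or vanish at the centre. We do not claim uniqueness. Nor do we
claim (iii) where the solution is unbounded, since the flux $u\Phi_v$ is not
known to be integrable there. The entropy inequalities of Proposition
\ref{limitentropy} hold in all of $\{r>0\}$.
\end{remark}

\section{Viscosity Approximate Solutions}

For an integer $j\ge2$, let $r_-=1/j$, $r_+=\min\{j,\ell\}$, and
$I_j=(r_-,r_+)$. Write $\mathcal Lf=r^{-2}(r^2f_r)_r$. On $I_j$ we solve
\begin{equation}\label{approx}
\begin{cases}
J_t=r^{-2}(y^2u)_r+\eps\mathcal LJ,\\
u_t=\mathcal N+\eps\mathcal Lu,\\
y^3=y_0(r_-)^3+3\int_{r_-}^rJ(t,s)s^2\,ds,\qquad b=y/r,\\
u=J_r=0\quad\text{at }r=r_\pm .
\end{cases}
\end{equation}
The third line says that $J=y_rb^2$, so $J$ is exactly the Jacobian of $y$.
Integrating the first line gives
\begin{equation}\label{yt}
y_t=u+\eps b^{-2}J_r .
\end{equation}
In particular, $y(t,r_\pm)$ do not depend on $t$.

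Let $E_j$ be the energy $E$ with the integral restricted to $I_j$, and let
$J_0=y_0'y_0^2/r^2$. We choose $u_0^j\in C_c^\infty(I_j)$ and a smooth
$J_0^j>0$, constant near $r_\pm$, such that
\begin{equation}\label{initial}
\begin{gathered}
\|(J_0^j-J_0,u_0^j-u_0)\|_{L^2(I_j)}+\|h(J_0^j)-h(J_0)\|_{L^1(I_j)}
+\|y_0^j-y_0\|_{L^\infty(I_j)}\le1/j,\\
E_j[y_0^j,u_0^j]\le E_0+1/j .
\end{gathered}
\end{equation}
Here $y_0^j$ is given by the third line of \eqref{approx}. To find $J_0^j$,
truncate $J_0$ to $[1/n,n]$, which does not increase $h(J_0)$, and then
approximate in $L^2$ by smooth functions with values in that interval.
Convergence of $J$ in $L^2(I_j)$ implies that of $y$ in $H^1(I_j)$, so
\eqref{initial} can be achieved.

\begin{theorem}\label{approxthm}
For each $j$ there is $\eps=\eps_j\in(0,1/j]$ such that \eqref{approx}, with
data $(J_0^j,u_0^j)$, has a solution $(J^j,u^j)\in C([0,j];H^1(I_j))$ with
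$J^j>0$. It is classical for $t>0$, and for $t\le j$,
\begin{equation}\label{energy}
E_j(t)+\frac\eps2\int_0^t\!\!\int_{I_j}(u_r^2+c^2J_r^2)r^2\,dr\,dt'\le E_0+\frac2j .
\end{equation}
\end{theorem}

\begin{proof}
In this proof, constants may depend on $j$, and $\|\cdot\|$ is the norm of
$L^2(I_j)$. As long as $J>0$, the function $y$ lies between its fixed boundary
values. So $b$ stays in a compact subset of $(0,\infty)$ that is independent of
$\eps$, and $c$ has a positive lower bound.

\smallskip
1. \emph{Local existence.} The system is a semilinear heat equation. Its
nonlinearity maps $\{J>0\}\subset H^1\times H^1_0$ into $L^2\times L^2$, and it
is Lipschitz on sets where $\|(J,u)\|_{H^1}+\|1/J\|_\infty$ is bounded. Hence
there is a local solution, which continues as long as this quantity stays
bounded \cite[Ch.~3]{Henry}. It is classical for $t>0$ by parabolic regularity.
If $J$, $1/J$, and $u$ are bounded, the nonlinearity grows at most linearly in
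the $H^1$ norm, which therefore cannot blow up. So it suffices to bound these
three functions.

\smallskip
2. \emph{Energy.} The variational derivative of the elastic energy is
$-\mathcal N$, and $y_t=0$ at $r_\pm$. Hence
$E_j'=\int(uu_t-\mathcal Ny_t)r^2dr$. By \eqref{yt},
\[
E_j'+\eps\int_{I_j}(u_r^2+c^2J_r^2)r^2\,dr
=-\eps\int_{I_j}\frac{r\beta'}{2b^2}(J-b^3)^2J_r\,dr .
\]
We have $\|J\|^2\le C(1+E_j)$ and
\begin{equation}\label{GN}
\|J\|_\infty^2\le C\|J\|(\|J\|+\|J_r\|).
\end{equation}
The right side of the energy identity is thus at most
\[
C\eps\|J_r\|\big(1+\|J\|^2+\|J\|^{3/2}\|J_r\|^{1/2}\big)
\le\frac\eps2\int_{I_j}c^2J_r^2r^2\,dr+C_j\eps(1+E_j)^3,
\]
with $C_j$ independent of $\eps$. Choose $\eps_j\le1/j$ with
$C_j\eps_j(E_0+3)^3\le j^{-2}$. A continuity argument gives \eqref{energy} on
the part of $[0,j]$ where the solution exists.

\smallskip
3. \emph{Maximum principle.} Constants may now depend on $\eps$ as well. Put
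\[
\Theta(J)=\frac12J^2+\int_J^1\sqrt{h''},\qquad Z_\pm=\Theta(J)\pm u .
\]
Then $\Theta''\ge1$, and $\Theta\to\infty$ as $J\to0$ or $J\to\infty$. Let
$Z(t)$ be the maximum of $Z_\pm(t,r)$ over $r$ and both signs.

At a maximum point, $\partial_rZ_\pm=0$ and $\mathcal LZ_\pm\le0$. This holds
also at an endpoint. Indeed, there $Z_+=Z_-$ and $\partial_rZ_+=-\partial_rZ_-$,
so both outward derivatives are nonnegative and hence vanish. At a maximum
point we thus have $u_r=\mp\Theta'J_r$, and
\[
\partial_tZ_\pm\le\pm b^2(c^2-\Theta'^2)J_r-\eps J_r^2
+\frac{2\Theta'Ju}{rb}\pm\frac{\beta'}{2r}(J-b^3)^2 .
\]
Since $c^2-\Theta'^2=\beta+2J\sqrt{h''}-J^2$, Young's inequality and Lemma
\ref{hlemma} give
\[
Z'(t)\le C\big(1+\|J\|_\infty^4+\|u\|_\infty^2+\|h(J)\|_\infty\big)
\qquad\text{for a.e. }t .
\]
The right side is integrable in time. This follows from \eqref{energy},
\eqref{GN}, and
\[
\|h(J)\|_\infty\le C\int_{I_j}(h+|h'J_r|)\,dr\le C+C\|\sqrt h\|\,\|cJ_r\| .
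\]
So $\Theta(J)+|u|$ is bounded, and the solution extends to $[0,j]$.
\end{proof}

\section{Uniform Estimates}

Fix $T>0$ and a compact interval $K\subset(0,\infty)$, with $K\subset(0,1]$ if
$\ell=1$. Set $Q=(0,T)\times K$ and take $j$ large. We often omit the index
$j$. From now on, $M$ may depend on $W$, $E_0$, $T$, $K$, and a given test
function. It never depends on $j$, on $N$, or on the generators of an entropy.

\subsection{The Deformation and the Stress}
Extend $J$ by $J_0$ to $(0,r_-)$. Since $y_0(0+)=0$, the number $b(t,r)^3$ is
the mean of $J$ over the ball of radius $r$. Jensen's inequality gives
\begin{equation}\label{jensen}
h(b^3)\le6(E_0+1)r^{-3}.
\end{equation}
So, on $Q$, $b$ stays in a fixed compact interval of $(0,\infty)$. All
estimates on entropies below are uniform for $b$ in such an interval.

By \eqref{energy}, $(J,u)$ is bounded in $L^\infty(0,T;L^2(K))$. Applying
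\eqref{GN} on $K$, we get
\begin{equation}\label{J4}
\eps\int_QJ^4\,dr\,dt\le M\sqrt\eps .
\end{equation}
Since $b^{-2}\le c/\sqrt{\mu_1}$, \eqref{yt} shows that $y_t-u\to0$ in
$L^2(r^2dr\,dt)$. Thus $y^j$ is bounded in
$L^\infty(0,T;H^1(K))\cap H^1(0,T;L^2(K))$. Along a subsequence, $y^j\to y$
uniformly on every $\overline Q$.

\begin{lemma}\label{stress}
For every finite $\rho\le\ell$,
\[
\int_0^T\!\!\int_{2r_-}^\rho\big(|\Phi_v|+|\Phi_b|+b^2|h'(J)|\big)r^2\,dr\,dt\le M(\rho).
\]
\end{lemma}

\begin{proof}
Write $h'=h'_+-h'_-$ with $h'_\pm\ge0$. Then $\Phi_v=\Phi^1-b^2h'_-$ and
$\Phi_b=\Phi^2-2vbh'_-$, where
\[
\Phi^1=(\mu_1+2\mu_2b^2)v+b^2h'_+,\qquad
\Phi^2=2\mu_1b+2\mu_2(b^3+v^2b)+2vbh'_+ .
\]

1. We claim that $\Phi^1$, $(1+b)\Phi^2$, and $v\Phi_v+b\Phi_b$ are bounded in
$L^1((r_-,\rho);r^2dr)$, uniformly in $t$. By \eqref{energy} and
$J|h'|\le M(1+h)$, only the terms $vbh'_+$ and $b^2h'_+$ need comment.

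If $b\ge1$, then $vbh'_+\le Jh'_+$. If $b\le1$, then $vbh'_+\le MvJ\le Mv^2$.
Next, $h'_+$ is monotone, so
\[
b^2h'_+(J)\le Jh'_+(J)+b^2h'_+(b^2)\le M\big(1+h(J)+h(b^2)\one_{b\ge1}\big).
\]
For $b\ge1$ we have $h(b^2)\le Mb^4$. By convexity and \eqref{jensen}, also
$h(b^2)\le h(b^3)/b\le Mr^{-3}/b$. Together these give
$h(b^2)\le Mr^{-12/5}$, which is integrable against $r^2dr$.

\smallskip
2. If $\ell=1$, take $\rho=1$. If $\ell=\infty$, increase $\rho$ by at most
one, depending on $j$, so that $\int_0^T|y_t(t,\rho)|^2dt\le M$. Let
\[
\bar y=y_0(r_-)+\bar v(t)(r-r_-)
\]
be the affine function that agrees with $y$ at $r_-$ and $\rho$. By
\eqref{jensen} and $y_0(r_-)\to0$, we have $M^{-1}\le\bar v\le M$. Also $\bar v'$
is bounded in $L^2(0,T)$, and $0\le\bar y/r\le b+M$.

Multiply the second equation in \eqref{approx} by $r^2\phi$, where
$\phi=\bar y-y$, and integrate over $(0,T)\times(r_-,\rho)$:
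\[
\iint\Big(\Phi_v\phi_r+\Phi_b\frac\phi r\Big)r^2
=-\Big[\int u\phi\,r^2dr\Big]_0^T+\iint(u\phi_t-\eps u_r\phi_r)r^2 .
\]
The right side is bounded by \eqref{energy}. Step 1 then yields
\[
\iint h'_-\Big(b^2\bar v+2vb\frac{\bar y}r\Big)r^2\,dr\,dt\le M .
\]
The integrand is nonnegative, and $\bar y/r\ge\bar v/2$ for $r\ge2r_-$.
\end{proof}

In particular, $u^2+J^2+|h'(J)|$ is bounded in $L^1(Q)$. Since $h=o(|h'|)$ as
$J\to0$, the function
\begin{equation}\label{Lambda}
\Lambda:=1+|u|+J+\big(|u|\sqrt{h(J)}+h(J)\big)\one_{J\le1}
\end{equation}
is equi-integrable on $Q$ along the sequence. By \eqref{initial}, it is also
equi-integrable on $K$ at $t=0$.

\subsection{Estimates for the Entropies}
Suppose that $\eta_J+q_u=S_1$ and $q_J+c^2\eta_u=S_2$. Since $c_J<0$, the
functions $A_\pm=\eta\pm q/c$ satisfy
\begin{equation}\label{tele}
(\partial_J\pm c\,\partial_u)A_\pm=\pm\frac{|c_J|}{2c}(A_+-A_-)+S_1\pm\frac{S_2}c .
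\end{equation}
Thus $A_+$ is transported along $w=$ const, and $A_-$ along $z=$ const.

In the direction of decreasing $J$ the system is cooperative. When $S_1=S_2=0$,
it preserves common upper and lower bounds of $A_\pm$; compare \cite{Dafermos}.
In the direction of increasing $J$, Gronwall's inequality loses only the factor
$c(N,b)/c(J,b)\le M$. With $\|\cdot\|_\infty$ the supremum in $u$, we obtain,
for all $J>0$,
\begin{equation}\label{sup}
\max_\pm\|A_\pm(J)\|_\infty\le M\max_\pm\|A_\pm(N)\|_\infty
+M\Big|\int_N^J\Big(\|S_1\|_\infty+\frac{\|S_2\|_\infty}c\Big)\,dJ'\Big| .
\end{equation}

\begin{lemma}\label{bounds}
Let $(\eta,q)$ be generated by $(\psi,\chi)$ at $J=N$. Suppose that
$m_i:=\|\psi^{(i)}\|_\infty+\|\chi^{(i)}\|_\infty$ is finite for $i=1,2$. Then
\begin{align}
&|\eta_u|+|\eta_J|/c\le Mm_1,\qquad |\partial_u^2A_\pm|\le Mm_2,\label{b1}\\
&|\eta_b|+|\eta_{ub}|+(|q_b|+|\eta_{Jb}|)/c\le C(1+J),\label{b2}\\
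&|\eta|\le C\Lambda,\qquad |q|\le C(\Lambda+|h'|),\qquad
|G|\le C(1+u^2+J^2+|h'|),\label{b3}\\
&|G|\le C(\Lambda+|q_b|)\quad\text{for }J\le2N,\label{b4}\\
&|q|+|q_b|\le C(\Lambda+m_2|h'|)\quad\text{if }\psi=0 .\label{b5}
\end{align}
Here $C$ depends, besides the parameters of $M$, only on $N$ and on an upper
bound for $|\psi(0)|+|\chi(0)|+m_1+m_2$.
\end{lemma}

\begin{proof}
The $u$-derivatives of $(\eta,q)$ solve \eqref{pair}, and $q_u=-\eta_J$. So
\eqref{sup} gives \eqref{b1}. The pairs $(\eta_b,q_b)$ and $(\eta_{ub},q_{ub})$
vanish at $J=N$. They have $S_1=0$, and $S_2=-\beta'\eta_u$ and
$S_2=-\beta'\eta_{uu}$, respectively. This gives \eqref{b2}, and also
$|\eta_{ub}|\le Mm_2|J-N|$.

Integrating \eqref{b1} in $J$ gives the bounds on $\eta$ and $q$, because
$\int_J^1c\le M(1+h)$ for $J\le1$ by Lemma \ref{hlemma}. The bounds on $G$
follow from \eqref{G}, since $Jc\le M(1+\sqrt h)$, $J|h'|\le M(1+h)$, and
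$c\le M(1+|h'|)$ for $J\le1$.

It remains to prove \eqref{b5} for $J\le N$. If $\psi=0$, the pair
$(\eta_u,q_u-\chi')$ vanishes at $J=N$ and has $S_1=-\chi''$, $S_2=0$. Hence
$|\eta_u|\le Cm_2$. Now use
\[
q=\chi+\int_J^Nc^2\eta_u\,dJ',\qquad
q_b=\int_J^N(\beta'\eta_u+c^2\eta_{ub})\,dJ' .\qedhere
\]
\end{proof}

The next lemma controls the flux and the source under strong compression.

\begin{lemma}\label{compression}
If $(\eta,q)$ is compactly generated, then $\eta$ and $q/c$ are bounded, and
\[
\sup_{u,b}(|q|+|q_b|)=o(|h'(J)|)\qquad\text{as }J\to0 .
\]
Hence $q$ and $G\one_{J\le1}$ are equi-integrable on $Q$ along the sequence.
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{sup}. Fix $b$, and let $\|\cdot\|$ be the norm
of $L^2(du)$. By \eqref{pair},
\[
\partial_J\big(\|\eta\|^2+c^{-2}\|q\|^2\big)=|h'''|c^{-4}\|q\|^2 .
\]
The same identity holds for $(\eta_u,q_u)$, so $\|\eta_u\|+\|q_u\|/c\le C$ for
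$J\le N$.

Use the variable $\sigma=\int_J^Nc^2$, for which $\sigma/|h'|\to1$ as $J\to0$.
For small $J$, \eqref{H2} and Lemma \ref{hlemma} give
\[
|h'''|c^{-6}\ge(MJc^4)^{-1}\ge(M\sigma^3)^{-1}.
\]
The identity above therefore implies $\int^\infty\|q\|^2\sigma^{-3}d\sigma<\infty$.
Moreover, $\|q\|$ is Lipschitz in $\sigma$, because $q_\sigma=\eta_u$. It
follows that $\|q\|=o(\sigma)$. Hence
$\|q\|_\infty^2\le\|q\|\,\|q_u\|=o(\sigma^2)$.

Differentiating \eqref{pair} twice in $b$ and using \eqref{sup}, we find
$|q|+|q_b|+|q_{bb}|\le Cc\le C|h'|$ for small $J$. So the functions
$b\mapsto q/|h'|$ are bounded in $C^2$. They tend to zero for each $b$,
uniformly in $u$. By the Arzel\`a--Ascoli theorem they tend to zero in $C^1$,
uniformly in $u$. The last assertion now follows from \eqref{b3}, \eqref{b4},
and Lemma \ref{stress}.
\end{proof}

We turn to strong extension. Put
\[
\kappa=h''(\infty),\quad c_\infty=\sqrt{\kappa+\beta},\quad
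\delta_N=h''(N)-\kappa,\quad
\gamma(b)=\beta'+\frac{4c_\infty^2}b=\frac{4\mu_2}{b^3}+\frac{4\kappa}b\ge0 .
\]
Then $\delta_N\downarrow0$ as $N\to\infty$, and
\begin{equation}\label{coupling}
\int_N^\infty\frac{|c_J|}c\,dJ\le M\delta_N .
\end{equation}
Define the strips
\[
\Sigma_L^\pm=\Big\{J\ge1,\ \Big|u\mp\int_1^Jc(s,b)\,ds\Big|\le L\Big\},\qquad
\Sigma_L=\Sigma_L^+\cup\Sigma_L^- .
\]
Fix a smooth convex $\chi_1$ with $\chi_1=0$ on $(-\infty,1]$ and $\chi_1'=1$
on $[2,\infty)$. For $L\ge1$, let $\chi_L(u)=L\chi_1(u/L)$.

\begin{lemma}\label{tension}
{\rm(i)} Let $(\eta,q)$ be compactly generated. For every $\delta>0$, there are
$C$ and $L$ such that
\[
|G|\le\delta(u^2+J^2)+C\Lambda+C\gamma J^2\one_{\Sigma_L}\qquad\text{for }J\ge1 .
\]
{\rm(ii)} Let $(\eta,q)$ be generated by $(0,\chi_L)$ at $J=N$. Then
\[
G\ge M^{-1}\gamma u^2\one_{\{w\le L,\ z\ge2L\}}-M\delta_N(u^2+J^2)-C_{N,L}\Lambda
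\qquad\text{for }J\ge2N .
\]
\end{lemma}

\begin{proof}
1. We pass to $b$-derivatives at fixed $v$. Let
\[
\dot\eta=\eta_b+\frac{2J}b\eta_J,\qquad \dot q=q_b+\frac2b(q+Jq_J).
\]
By \eqref{pair} and \eqref{G},
\begin{equation}\label{Gdot}
G=u\dot\eta+(J-b^3)\dot q+2b^2q
+(J-b^3)\Big(\frac\gamma2J+\frac{2J}b(h''-\kappa)-\frac{\beta'b^3}2\Big)\eta_u .
\end{equation}
Put $(\tilde\eta,\tilde q)=(\dot\eta,\dot q)-\frac{2\theta}b(\eta,q)$, with
$\theta=0$ in case (i) and $\theta=1$ in case (ii). Differentiating
\eqref{pair} shows that this pair has the sources
\[
S_1=0,\qquad S_2=-\Big(\gamma+\frac4b(h''-\kappa)+\frac2bJh'''\Big)\eta_u .
\]
It is bounded on $\{J=N\}$; in case (ii) it equals $(-2N\chi_L'/b,0)$ there.

In case (i), the pair $(\eta,q)$ has compact support in $u$ on every line
$J=$ const. In that case we let $N$ denote any level above the generating one,
and define $w,z$ by \eqref{wz} with this $N$. The bound \eqref{b1} is not
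affected.

\smallskip
2. Let $J>N$, so that $w<z$. Below, $O(\cdot)$ has a constant $M$ (times
$1+m_1$), while $O'(\cdot)$ may also depend on $N$ and on the pair. Let
$f_\pm=\partial_uA_\pm|_{J=N}$, and let $\bar f_\pm$ be the mean of $f_\pm$
over $[w,z]$. By \eqref{tele} and \eqref{coupling},
\[
\eta_u=\tfrac12\big(f_+(w)+f_-(z)\big)+O(\delta_N).
\]
Moreover, $c=c_\infty+O(\delta_N)$ and $\int_N^Js|h'''(s)|\,ds\le\delta_NJ$.
The quantities $u+cJ-z$ and $u-cJ-w$ are $O(\delta_NJ)+O'(1)$.

Integrate \eqref{tele} for $\tilde A_\pm=\tilde\eta\pm\tilde q/c$ along the
characteristics, starting from $J=N$. By \eqref{sup},
$\tilde A_\pm=O(J)+O'(1)$, so the coupling term contributes
$O(\delta_NJ)+O'(1)$. Along each characteristic, the other Riemann invariant
crosses $[w,z]$ with speed $2c$. Therefore
\begin{align*}
\tilde A_+&=-\frac{\gamma J}{2c_\infty}\big(f_+(w)+\bar f_-\big)+O(\delta_NJ)+O'(1),\\
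\tilde A_-&=\phantom{-}\frac{\gamma J}{2c_\infty}\big(f_-(z)+\bar f_+\big)+O(\delta_NJ)+O'(1).
\end{align*}
Now $2(u\tilde\eta+J\tilde q)=(u+cJ)\tilde A_++(u-cJ)\tilde A_-$, and $w+z=2u$.
Substitution in \eqref{Gdot} gives
\begin{equation}\label{expansion}
\begin{aligned}
G={}&\frac{\gamma J}{4c_\infty}\Big[u\big(f_-(z)-f_+(w)\big)+w\bar f_+-z\bar f_-\Big]
+\frac{2\theta}b(u\eta+Jq)\\
&+O\big(\delta_N(u^2+J^2)\big)+O'(\Lambda).
\end{aligned}
\end{equation}

3. In case (i), choose $N$ so large that the first error is at most
$\delta(u^2+J^2)$. The functions $f_\pm$ have compact support, so
$J\bar f_\pm=O'(1)$. For large $L$, both $f_+(w)$ and $f_-(z)$ vanish outside
$\Sigma_L$, and $|u|\le CJ$ on $\Sigma_L$. For $1\le J\le N$ we have
$G=O'(\Lambda)$. This proves (i).

\smallskip
4. In case (ii), $f_\pm=\pm\chi_L'/c_N$, where $c_N=c(N,b)$. After an
integration by parts, the first term of \eqref{expansion} equals
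\[
\frac{\gamma J}{2c_\infty c_N(z-w)}\int_w^zu(u-s)\chi_L''(s)\,ds .
\]
For $J\ge2N$, the ratio $J/(z-w)$ lies in $[M^{-1},M]$. Also $\chi_L''$ is a
probability density supported in $[L,2L]$. So this term is at least
$M^{-1}\gamma u^2\one_{\{w\le L,\,z\ge2L\}}-C|u|$.

For the second term, note that $A_\pm=O(|u|+J)$. Hence $A_+=\chi_L(w)/c_N$ and
$A_-=-\chi_L(z)/c_N$, up to $O(\delta_N(|u|+J))$. Since
$\chi_L(s)=s_++O'(1)$, we obtain, up to the errors already present in
\eqref{expansion},
\[
u\eta+Jq=\frac{z\,w_+-w\,z_+}{2c_N}.
\]
The right side is nonnegative because $w<z$. This proves (ii).
\end{proof}

\subsection{Entropy Production}

\begin{proposition}\label{production}
For every pair as in Lemma \ref{bounds}, the approximate solutions satisfy
\[
(r^2\eta)_t+(y^2q+g^j)_r=rG-D^j+e^j,\qquad
D^j=\frac{\eps r^2}2\sum_\pm\partial_u^2A_\pm\,(u_r\mp cJ_r)^2 .
\]
Here $g^j,e^j\to0$ in $L^1(Q)$, $\|D^j\|_{L^1(Q)}\le Mm_2$, and $G$ is bounded
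in $L^1(Q)$.
\end{proposition}

\begin{proof}
We have $\eta_{JJ}=c^2\eta_{uu}$ and $\partial_u^2A_\pm=\eta_{uu}\mp\eta_{uJ}/c$.
So $D^j$ is $\eps r^2$ times the Hessian of $\eta$ in $(J,u)$, evaluated on
$(J_r,u_r)$. The chain rule, \eqref{approx}, and \eqref{yt} give the identity
with
\[
g^j=-\eps r^2(\eta_JJ_r+\eta_uu_r),\qquad
e^j=\frac{\eps r}{b^2}\big(\eta_bJ_r-(J-b^3)(\eta_{Jb}J_r+\eta_{ub}u_r)\big).
\]
By Lemma \ref{bounds}, $|g^j|+|e^j|\le C\eps(1+J)^2(|u_r|+c|J_r|)$. The
assertions follow from \eqref{energy}, \eqref{J4}, \eqref{b1}, and \eqref{b3}.
\end{proof}

\section{Compensated Compactness}

We follow the method of Tartar \cite{Tartar}. Our fluxes are only
equi-integrable, so we need the following form of the div-curl lemma. Its proof
uses the interaction identity of Bony and Varadhan; see \cite{GP}.

\begin{lemma}\label{divcurl}
For $i=1,2$, let $U_i^j,V_i^j$ be $C^1$ functions on an open subset of $\R^2$.
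Suppose that $U_i^j\rightharpoonup U_i$ weakly-$*$ in $L^\infty$, that
$V_i^j\rightharpoonup V_i$ weakly in $L^1$, and that
$\partial_tU_i^j+\partial_rV_i^j$ is bounded in $L^1$. Then
$U_1^jV_2^j-U_2^jV_1^j\to U_1V_2-U_2V_1$ in $\mathcal D'$.
\end{lemma}

\begin{proof}
The hypotheses are preserved under multiplication by cutoff functions. So we
may assume a common compact support, and need only show that the integrals
converge. Let
\[
\omega_\delta=\frac1{2\delta}\one_{[-\delta,\delta]},\qquad
\vartheta_\delta(r)=\frac{\operatorname{sgn}r}2\Big(1-\frac{|r|}\delta\Big)_+ .
\]
With convolution in $r$, we have $(\vartheta_\delta*U)_r=U-\omega_\delta*U$ and
$|\vartheta_\delta*U|\le\delta\|U\|_\infty$. Integrate
$\frac d{dt}\int U_2^j\,(\vartheta_\delta*U_1^j)\,dr$ in time. Since
$\vartheta_\delta$ is odd, we get, uniformly in $j$,
\[
\iint(U_1^jV_2^j-U_2^jV_1^j)
=\iint\big((\omega_\delta*U_1^j)V_2^j-(\omega_\delta*U_2^j)V_1^j\big)+O(\delta).
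\]
For fixed $\delta$, the sequence $\omega_\delta*U_i^j$ is bounded in
$W^{1,1}(\R^2)\cap L^\infty$. So it converges in measure to
$\omega_\delta*U_i$. As the $V_i^j$ are equi-integrable, we can pass to the
limit on the right. Then let $\delta\to0$.
\end{proof}

By \eqref{energy}, $(J^j,u^j)$ is locally tight in $(0,\infty)\times\R$. The
fundamental theorem on Young measures \cite{Ball89} gives a subsequence and
probability measures $\nu_{t,r}$ on this set with the following property. If
$f$ is continuous and $f(J^j,u^j,b^j)$ is equi-integrable, then its weak limit
is $\av f:=\int f(\cdot,\cdot,b)\,d\nu_{t,r}$. By Lemmas \ref{hlemma} and
\ref{stress} and lower semicontinuity, $\av c<\infty$ a.e.

By Lemma \ref{compression} and Proposition \ref{production}, Lemma
\ref{divcurl} applies to $U=r^2\eta$ and $V=y^2q+g^j$ for compactly generated
pairs. Hence, for a.e.\ $(t,r)$,
\begin{equation}\label{tartar}
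\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}.
\end{equation}
Use a countable, uniformly dense family of generators at $J=1$, so that the
exceptional set is independent of the pairs. All bounded continuous data are
bounded, locally uniform limits of such generators. The corresponding pairs
converge pointwise, with $|\eta|+|q|/c\le C$. By dominated convergence,
\eqref{tartar} holds for all pairs whose $A_\pm$ are bounded continuous
solutions of the homogeneous system \eqref{tele} along the characteristics,
with $b=b(t,r)$ frozen.

The reduction below exploits the singularities of entropy kernels, as in
\cite{Serre,LPS,PT}. It needs no bound on the support of the measure.

\begin{proposition}\label{reduction}
Fix $b>0$. Let $\nu$ be a probability measure on $(0,\infty)\times\R$ with
$\av c<\infty$. Suppose that \eqref{tartar} holds for all pairs with bounded
continuous $A_\pm$. Then $\nu$ is a Dirac mass.
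\end{proposition}

\begin{proof}
1. \emph{The kernel.} Use the coordinates $k=\int_J^1c$ and $w=u+k$, which
range over $\R^2$. The function $a(k)=|h'''|/(4c^3)$ is continuous and
positive. It is bounded, since $a\le K_0/(4Jc)$ and $Jc$ is bounded below. Also
\[
\alpha(k):=\exp\Big(-\int_{-\infty}^ka\Big)=(c_\infty/c)^{1/2}.
\]
In these coordinates, the homogeneous system \eqref{tele} reads
\[
\partial_k(A_+/\alpha)=aA_-/\alpha,\qquad
(\partial_k+2\partial_w)(A_-/\alpha)=aA_+/\alpha .
\]
For $\tau\ge0$, solve by iteration
\[
p_+(\tau,k)=\int_{-\infty}^ka(s)p_-(\tau,s)\,ds,\qquad
p_-(\tau,k)=\tfrac12a\big(k-\tfrac\tau2\big)
+\int_{k-\tau/2}^ka(s)p_+(\tau-2(k-s),s)\,ds .
\]
The $n$-th term of the series is continuous, nonnegative, and at most
$\frac12\|a\|_\infty(\int_{-\infty}^ka)^n/n!$. So $P_\pm=\alpha p_\pm$ are
bounded, continuous, and strictly positive on $\{\tau\ge0\}$. Set $P_\pm=0$ for
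$\tau<0$. For every $f\in C_c(\R)$, the functions
\[
A_+=\alpha(k)f(w)+\int P_+(w-\xi,k)f(\xi)\,d\xi,\qquad
A_-=\int P_-(w-\xi,k)f(\xi)\,d\xi
\]
form a bounded continuous solution.

\smallskip
2. \emph{An identity of measures.} Disintegrate $\nu=\pi(dw)\nu_w(dk)$. We have
\[
\av{A_++A_-}=\int f\,d\mathsf e,\qquad \av{c(A_+-A_-)}=\int f\,d\mathsf g,
\]
where $\mathsf e=e_0\pi+e_1d\xi$ and $\mathsf g=g_0\pi+g_1d\xi$. Here $e_1,g_1$
are bounded, $g_0\in L^1(\pi)$, and $e_0(\xi)=\int\alpha\,d\nu_\xi>0$.

For two such solutions,
$\eta_1q_2-\eta_2q_1=\frac c2(A_-^1A_+^2-A_+^1A_-^2)$. Since $f_1,f_2$ are
arbitrary, \eqref{tartar} is the following identity of Radon measures on
$\R^2$:
\begin{equation}\label{measures}
\begin{aligned}
\mathsf e(d\xi')\mathsf g(d\xi)-\mathsf g(d\xi')\mathsf e(d\xi)
={}&H(\xi',\xi)\,d\xi'\,\pi(d\xi)-H(\xi,\xi')\,\pi(d\xi')\,d\xi\\
&+R(\xi',\xi)\,d\xi'\,d\xi,
\end{aligned}
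\end{equation}
where
\begin{align*}
H(\xi',\xi)&=2\int c\,\alpha\,P_-(\xi-\xi',k)\,\nu_\xi(dk),\\
R(\xi',\xi)&=2\big\langle c\big(P_-(w-\xi',k)P_+(w-\xi,k)
-P_+(w-\xi',k)P_-(w-\xi,k)\big)\big\rangle .
\end{align*}
Note that $H>0$ for $\xi'\le\xi$, and $H=0$ for $\xi'>\xi$.

\smallskip
3. \emph{The marginal $\pi$ is singular.} Let $\hat\pi,\hat e,\hat g$ be the
densities of the absolutely continuous parts of $\pi,\mathsf e,\mathsf g$. By
\eqref{measures}, for a.e.\ $\xi'<\xi$,
\[
\hat e(\xi')\hat g(\xi)-\hat g(\xi')\hat e(\xi)=H(\xi',\xi)\hat\pi(\xi)+R(\xi',\xi).
\]
Almost every $\xi$ is a Lebesgue point of $\hat e$ and $\hat g$, and is not an
atom of $\pi$. Average over $\xi'\in(\xi-\delta,\xi)$ and let $\delta\to0$. The
left side tends to zero. By dominated convergence,
$R(\xi',\xi)\to R(\xi,\xi)=0$. Where $\hat\pi(\xi)>0$, also
$H(\xi',\xi)\to H(\xi,\xi)>0$. Hence $\hat\pi=0$ a.e.

\smallskip
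4. \emph{Conclusion.} Let $Y$ be a Lebesgue null set that carries $\pi$.
Restricting \eqref{measures} to $Y\times Y$ shows that $g_0=s_0e_0$ $\pi$-a.e.,
for a constant $s_0$. Restricting it to $(\R\setminus Y)\times Y$ gives
\[
\big(s_0e_1(\xi')-g_1(\xi')\big)e_0(\xi)=H(\xi',\xi)
\qquad d\xi'\otimes\pi\text{-a.e.}
\]
For fixed $\xi'$, the sign of the left side does not depend on $\xi$. The right
side is positive for $\xi>\xi'$ and zero for $\xi<\xi'$. So, for a.e.\ $\xi'$,
the measure $\pi$ is carried by one side of $\xi'$. Thus $\pi$ is a Dirac mass,
and $u+k$ is constant $\nu$-a.e.

The map $(\eta,q)(J,u)\mapsto(\eta,-q)(J,-u)$ preserves \eqref{pair}. So the
same argument shows that $-u+k$ is constant $\nu$-a.e.
\end{proof}

The Young measures are therefore Dirac masses, which means convergence in
measure. Along a further subsequence,
\begin{equation}\label{ae}
(J^j,u^j)\to(J,u)\quad\text{a.e.\ and in }L^p_{\rm loc},\ p<2,\qquad J>0\ \text{ a.e.}
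\end{equation}
Clearly $J=y_rb^2$ and $u=y_t$. By Fatou's lemma, $u^2+J^2+|h'(J)|\in L^1(Q)$
for every $Q$.

\section{Convergence to Admissible Solutions}

For $\zeta\in C_c^\infty([0,\infty)\times(0,\ell))$, define
\[
\cI[\eta,q;\zeta]=\iint\big(r^2\eta\,\zeta_t+y^2q\,\zeta_r+rG\zeta\big)\,dr\,dt
+\int r^2\eta(J_0,u_0,y_0/r)\,\zeta(0,r)\,dr,
\]
evaluated on the limit. Let $\cI^j$ be the same expression for the $j$-th
approximate solution and its initial data. For a pair as in Lemma \ref{bounds},
the initial terms converge, by \eqref{initial} and \eqref{b3}. By Proposition
\ref{production},
\begin{equation}\label{Ij}
\cI^j=\iint D^j\zeta\,dr\,dt+o(1)\qquad\text{as }j\to\infty .
\end{equation}

\subsection{Concentration under Extension}
If $\gamma>0$, then \eqref{radial} behaves for large $J$ like the variational
wave equation. The next argument is modelled on the higher integrability
estimate of Zhang--Zheng \cite{ZZ} for that equation. We use entropies of
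linear growth, whose fluxes can be controlled under compression.

\begin{lemma}\label{strips}
For every $L_0$, the sequence $\gamma J^2\one_{\Sigma_{L_0}}$ is
equi-integrable on compact subsets of $[0,\infty)\times(0,\ell)$.
\end{lemma}

\begin{proof}
Fix $\zeta\ge0$, $N\ge1$, and $J_*\ge1$. Let
$X^j=\gamma J^2\one_{\Sigma_{L_0}^+\cap\{J>J_*\}}$, evaluated on the $j$-th
solution. Take $L\ge1+L_0+\sup_b\int_1^Nc$, and let $(\eta,q)$ be generated by
$(0,\chi_L)$ at $J=N$. Then $m_1=1$ and $m_2\le M/L$.

On $\Sigma_{L_0}^+$ we have $w\le L$. For large $J$, we also have $z\ge2L$ and
$u\ge J/M$ there. By \eqref{b3}--\eqref{b5} and Lemma \ref{tension}(ii), the
function
\[
r^2\eta\,\zeta_t+y^2q\,\zeta_r+rG\zeta-M^{-1}\zeta X^j
+M\delta_N(u^2+J^2)+\frac{C_N}L|h'|+C_{N,L}\Lambda
\]
is nonnegative on the support of $\zeta$, for the $j$-th solution.

Apply Fatou's lemma to it, using \eqref{ae}. The term $\Lambda$ converges in
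$L^1$. The two terms before it have integrals at most $M\delta_N+C_N/L$. Also
$\limsup_jX^j\le\gamma J^2\one_{J\ge J_*}$ a.e., and $\cI^j\le M/L+o(1)$ by
\eqref{Ij}. We obtain
\[
M^{-1}\limsup_j\iint\zeta X^j\le-\cI[\eta,q;\zeta]+M\delta_N+\frac{C_N}L
+M\iint\zeta J^2\one_{J\ge J_*}.
\]
By finite propagation speed, $(\eta,q,G)$ vanishes on any given compact set of
states once $L$ is large. The bounds \eqref{b3} are uniform in $L$. So
$\cI[\eta,q;\zeta]\to0$ as $L\to\infty$, by dominated convergence.

Let $L\to\infty$, then $N\to\infty$, and then $J_*\to\infty$. This proves the
claim for $\Sigma_{L_0}^+$. For $\Sigma_{L_0}^-$, use the pair
$(-\eta,q)(J,-u,b)$, whose source is $G(J,-u,b)$.
\end{proof}

\begin{proposition}\label{limitentropy}
Let $(\eta,q)$ be compactly generated. Then $|\cI[\eta,q;\zeta]|\le Mm_2$.
Suppose in addition that $\zeta\ge0$, and that $\partial_u^2A_\pm\ge-\delta$
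for some $\delta\ge0$, for all $(J,u)$ and all $b$ allowed by \eqref{jensen} on
the support of $\zeta$. Then
\[
\cI[\eta,q;\zeta]\ge-2\delta E_0\|\zeta\|_\infty .
\]
\end{proposition}

\begin{proof}
By Lemmas \ref{compression}, \ref{tension}(i), and \ref{strips}, the sequences
$\eta$, $q$, and $G$ are equi-integrable on the support of $\zeta$. So
$\cI^j\to\cI$ by \eqref{ae}. Now use \eqref{Ij}, the formula for $D^j$, and
\eqref{energy}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

1. \emph{The momentum equation.} Choose $\Psi\in C_c^\infty(\R)$ with
$\Psi(s)=s$ on $[-1,1]$. Consider the pair generated by $(L\Psi(u/L),0)$ at
$J=1$. It has $m_1\le M$ and $m_2\le M/L$, so $|\cI|\le M/L$ by Proposition
\ref{limitentropy}.

On any compact set of states, it agrees for large $L$ with the pair
$(u,-h'-\beta J+\beta)$. By \eqref{b3} and dominated convergence, $\cI$
vanishes for the latter pair. Subtracting the trivial pair $(0,\beta)$, we get
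\begin{equation}\label{weak}
\iint\Big(u\zeta_t-\Phi_v\zeta_r-\Phi_b\frac\zeta r\Big)r^2\,dr\,dt
+\int u_0\zeta(0,r)r^2\,dr=0
\end{equation}
for all $\zeta\in C_c^\infty([0,\infty)\times(0,\ell))$.

\smallskip
\noindent
2. \emph{The centre.} By Lemma \ref{stress} and Fatou's lemma,
$r^2(|\Phi_v|+|\Phi_b|)$ is integrable on bounded subsets of
$(0,\infty)\times(0,\ell)$. The map $\by$ is bounded near $X=0$, so its
distributional gradient has no singular part there. With $\omega=X/r$,
\[
DW(\nabla\by)=\Phi_v\,\omega\otimes\omega+\tfrac12\Phi_b\,(I-\omega\otimes\omega).
\]
Given $\varphi$ as in Definition \ref{def}(ii), we average over spheres, as in
\cite{Schrecker}, and put
\[
\zeta(t,r)=\int_{S^2}\varphi(t,r\omega)\cdot\omega\,d\omega .
\]
Then $\int_{S^2}\omega\cdot(\nabla\varphi)\omega\,d\omega=\zeta_r$ and
$\int_{S^2}\dive\varphi\,d\omega=\zeta_r+2\zeta/r$. So (ii) is exactly
\eqref{weak} for this $\zeta$, which satisfies $|\zeta|\le Cr$.

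Multiply $\zeta$ by a cutoff that vanishes for $r<\delta$ and equals one for
$r>2\delta$. This changes $\zeta_t$, $\zeta_r$, and $\zeta/r$ by functions that
are bounded uniformly in $\delta$ and supported in $\{r\le2\delta\}$. Letting
$\delta\to0$ proves (ii).

\smallskip
\noindent
3. \emph{The energy inequality.} By \eqref{energy}, \eqref{ae}, and Fatou's
lemma, $E[y(t),u(t)]\le E_0$ for a.e.\ $t$. Together with \eqref{weak}, this
shows that $u$ has a weakly continuous representative with $u(0)=u_0$. Uniform
convergence gives $y(0)=y_0$, and $y(t,1)=1$ if $\ell=1$. The bound
\eqref{jensen} passes to the limit. If $\ell=\infty$, it gives $b\to1$ as
$r\to\infty$.

Given any $t$, choose $t_i\to t$ at which the energy inequality holds. Then
$y(t_i)\to y(t)$ locally uniformly and weakly in $H^1_{\rm loc}(0,\ell)$. So
$F$, $\cof F$, and $J$ converge weakly in $L^2_{\rm loc}$. Extend $h$ by
$+\infty$ to $J\le0$. The integrand of $E$ is then nonnegative, convex, and
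lower semicontinuous in $(u,F,\cof F,J)$. Hence $E[y(t),u(t)]\le E_0$, and in
particular $J(t)>0$ a.e. This proves (i).

\smallskip
\noindent
4. \emph{Local dissipation.} Let $\zeta\ge0$ be supported in an open set as in
(iii), and take $N$ with $\delta_N\le1$. For any $L$, there is
$\psi\in C_c^\infty(\R)$ with
\[
\psi(u)=\tfrac12u^2\ \text{ on }[-L,L],\qquad -\delta_N\le\psi''\le1 .
\]
Let $(\eta,q)$ be generated by $(\psi,0)$ at $J=N$. The functions
$\partial_u^2A_\pm$ solve the homogeneous system \eqref{tele} with data
$\psi''$. So they are at least $-\delta_N$ for $J\le N$. By \eqref{b1} and
\eqref{coupling}, they are at least $-M\delta_N$ for $J\ge N$. Proposition
\ref{limitentropy} gives $\cI[\eta,q;\zeta]\ge-M\delta_N$, with $M$ independent
of $L$ and $N$.

The states taken on the support of $\zeta$ lie in a compact set. For large $L$,
the pair agrees near this set with the pair generated by $(\frac12u^2,0)$ at
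$J=N$. The latter differs from $(\eta^*,q^*)$ by a trivial pair. Hence
$\cI[\eta^*,q^*;\zeta]\ge-M\delta_N$. Letting $N\to\infty$ proves (iii).

\smallskip
\noindent
5. \emph{Absence of cavities.} By (i), $y(t,\cdot)$ is continuous and strictly
increasing. Suppose that $y(t,0+)>0$, so that $b\ge y(t,0+)/r$. If $\mu_2>0$,
this contradicts $\int_0^1b^4r^2dr<\infty$. If $h$ is superlinear, it
contradicts \eqref{jensen}. In either case $y(t,0+)=0$, and $\by(t,\cdot)$ is a
homeomorphism of $\overline\Omega$. \qed

\end{document}
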